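# Connectivity Properties of Complements of Small Sets in Euclidean Buildings and Symmetric Spaces and Applications to Discrete Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a product of symmetric spaces and Euclidean buildings of total rank $d$, and let $\Gamma$ be a discrete group of isometries with a spectral gap. We show that complexes of dimension less than $d$ can be homotoped off every subset of $\Gamma\backslash X$ of small relative volume. For non-uniform lattices on buildings, this determines the finiteness length without any appeal to arithmeticity.

The same result gives cosystolic expansion below the rank, with arbitrary coefficients, for locally symmetric spaces and for quotients of buildings of any thickness. It also shows that a lattice in a simple Lie group of real rank $d$ fixes a point whenever it acts on a CAT(0) complex of dimension less than $d$.

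## 1 Introduction

Let $G=G_1\times\cdots\times G_s$, where each factor is of one of two kinds:

- the group of $k$-points of a simply connected, almost simple, isotropic algebraic group over a local field $k$;
- the group of type-preserving automorphisms of a thick, locally finite, biregular tree.

We denote by $X$ the product of the associated symmetric spaces, buildings and trees, and by $d$ the sum of their ranks. We call $G$ *simple of higher rank* if $s=1$, $d\geq2$, and $\operatorname{char}k\neq2$.

Work of Bux and Wortman [BW07, BW11], completed by Bux, Köhl and Witzel [BKW13], established the Rank Theorem:

**Theorem 1.1.** *An $S$-arithmetic subgroup of a connected, absolutely almost simple, isotropic group over a global function field is of type $F_{d-1}$ and not of type $F_d$, where $d$ is the sum of the local ranks.*

Here type $F_m$ means that the group has a classifying space with finitely many cells in dimensions up to $m$. The positive half of Theorem 1.1 says that the cusps can be cut out of $X$ without harming its connectivity below dimension $d-1$. The proofs cited above use the precise shape of the cusps, as given by reduction theory. One may ask whether the shape matters at all. We show that only the size does.

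Fix a point $o\in X$ whose coordinates in the building factors are special vertices. Scale the metric so that every point lies within distance $1/2$ of the orbit $Go$, and fix a Haar measure $\mu$ on $G$. For a discrete subgroup $\Gamma\le G$ and a $\Gamma$-invariant set $B\subseteq X$, put
$$|B|=|B|_\Gamma:=\mu\{\Gamma g\in\Gamma\backslash G:\ \operatorname{dist}(go,B)<1\}.$$
In particular, $|X|$ is the covolume of $\Gamma$, which may be infinite. The notion of a spectral gap is recalled in Section 2. If $G$ is simple of higher rank, then *every* discrete subgroup has a spectral gap, with constants that depend only on $G$.

**Theorem 1.2.** *Suppose $\Gamma\le G$ is discrete and has a spectral gap. There are $\varepsilon,L>0$, depending only on $G$ and the gap constants, with the following property.*

*Every $\Gamma$-invariant set $B\subseteq X$ with $|B|<\infty$ and $|B|\le\varepsilon|X|$ lies in a $\Gamma$-invariant set $B^*$ with $|B^*|\le L|B|$ such that the following holds. If $\Gamma$ acts freely and cocompactly on a simplicial complex $Z$ of dimension at most $d-1$, then every equivariant map $f\colon Z\to X$ is equivariantly homotopic to a map that misses $B$. The homotopy is stationary outside $f^{-1}(B^*)$.*

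Taking $B$ to be a deep cusp, we obtain a rank theorem for lattices that need not be arithmetic, or even linear:

**Theorem 1.3.** *Suppose all factors of $X$ are buildings or trees, and let $\Gamma\le G$ be a lattice with a spectral gap. Then $\Gamma$ is of type $F_{d-1}$. If $\Gamma$ is not cocompact, it is not of type $F_d$.*

The second assertion is due to Gandini [Gan12]. It shows that $d-1$ cannot be replaced by $d$ in Theorem 1.2.

Unlike Theorem 1.1, Theorem 1.2 also has content for cocompact lattices and for groups of infinite covolume. Call a $\Gamma$-invariant triangulation of $X$ *$D$-bounded* if $\Gamma$ acts freely on its simplices, each simplex has diameter at most $D$, and each unit ball meets at most $D$ simplices. Let $\#M\le\infty$ be the number of cells of the quotient $M$. For a cochain $\alpha$ on $M$, let $\|\alpha\|$ be the number of cells in its support.

**Theorem 1.4.** *Suppose $\Gamma$ has a spectral gap, and let $M$ be the quotient of a $D$-bounded triangulation. There are $\varepsilon,L>0$, depending only on $G$, $D$ and the gap constants, with the following property. Let $i<d$, and let $\alpha$ be a finitely supported $i$-cocycle on $M$, with values in any local system of abelian groups. If $\|\alpha\|\le\varepsilon\,\#M$, then $\alpha=\delta\beta$ for a cochain $\beta$ with $\|\beta\|\le L\|\alpha\|$.*

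**Corollary 1.5.** *Let $G$ be simple of higher rank, and let $M$ be as in Theorem 1.4.*

1. *If $M$ is a finite simplicial complex, then its $(d-1)$-skeleton is a cosystolic expander. For every continuous map of that skeleton to $\mathbb R^{d-1}$, some point lies in the images of a definite proportion of the $(d-1)$-simplices. The constants depend only on $G$ and $D$.*
2. *If $X$ is a symmetric space and $M$ is compact, there is $c>0$ such that the following holds in every connected finite cover $M'$ of $M$. Every Lipschitz cycle $z$ modulo $2$ of codimension less than $d$ with $\operatorname{vol}z\le c\operatorname{vol}M'$ bounds a chain of volume at most $c^{-1}\operatorname{vol}z$.*
3. *If $M$ is infinite, then $H^i_c(M;A)=0$ for all $i<d$ and all local systems $A$. If moreover $X$ is a symmetric space, then $\Gamma$ has homological dimension at most $\dim X-d$.*

Part (3) applies, for example, to every subgroup of infinite index in a torsion-free cocompact lattice. Our last application combines cusps with infinite covolume.

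**Theorem 1.6.** *Let $G$ be simple of higher rank and let $\Gamma\le G$ be a lattice, assumed cocompact if $\operatorname{char}k>0$. Whenever $\Gamma$ acts by permuting cells on an acyclic CW complex of dimension less than $d$, some cell has a finite orbit. In particular, every isometric cellular action of $\Gamma$ on a complete CAT(0) complex of dimension less than $d$ has a fixed point.*

For non-archimedean $k$, the action on $X$ itself shows that the dimension bound is optimal.

When $G$ has factors of rank one, the spectral gap remains a hypothesis in our results. We leave open the following:

**Question 1.7.** *Is every lattice in a product of $d$ tree groups whose projections to all proper subproducts are dense of type $F_{d-1}$?*

### 1.1 Background

The history of Theorem 1.1 begins with Stuhler [Stu80] and is told in [BW07, BKW13]. The proofs in [BW11, BKW13] rest on Morse theory and on the hemisphere complexes of Schulz [Sch13]. With rational coefficients, finiteness properties have also been approached through higher property (T); see [BS25, Mar26].

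Gromov [Gro10] asked for topological expanders of bounded degree. They were found by Kaufman, Kazhdan and Lubotzky [KKL16] in dimension two and by Evra and Kaufman [EK24] in all dimensions, as skeleta of quotients of buildings. These arguments need the residue field to be large in terms of the dimension, and they do not apply to symmetric spaces.

For manifolds, Bader and Sauer [BS24] derived uniform waist inequalities in codimension two from property (T). Frączyk and Lowe [FL24] obtained results in this direction from minimal submanifolds. That such phenomena should persist in all degrees below the rank is part of the conjectural picture described in [BS25]. Gaps in the homological dimension of non-lattices were studied by Connell, McReynolds and Wang [CMW25].

The fixed point property in Theorem 1.6 was introduced by Farb [Far09], who proved it for $\mathrm{SL}_n(\mathbb Z)$ and related groups. For cocompact lattices in $\mathrm{SL}_n(\mathbb R)$, it is proved in [FL24] in dimensions below $\lfloor n/8\rfloor$. As far as we know, Theorem 1.4 is new for symmetric spaces and for small residue fields, and the full range of dimensions in Theorem 1.6 is new for general lattices in real groups.

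### 1.2 Outline of the proof of Theorem 1.2

Fix a large number $R$. Given $B$, let $B'$ be the set of points from which a walk of length $R$ into a random Weyl chamber has a noticeable chance of ending near $B$. The endpoints within one Weyl chamber are covered by polynomially many unit balls, whereas the spectral gap provides exponential decay. It follows that $|B'|\le|B|/2$.

Now suppose $f\colon Z\to X$ misses $B'$. We label small pieces of $Z$ by random chambers at infinity and join these labels by galleries. Since the building at infinity is $(d-2)$-connected, this yields a continuous field of directions along $f$. By the Lovász Local Lemma, the labels can be chosen so that no geodesic of length $R$ in these directions ends in $B$. So $f$ can be pushed off $B$.

The sets $B,B',B'',\dots$ thus play the part of nested horoballs. They eventually leave every compact set, and we push $f$ off them in reverse order.

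The idea of moving a simplex far out toward random chambers at infinity comes from Leuzinger and Young [LY21], who used it to bound filling volumes in arithmetic groups. Random cones in spherical buildings appear in [Gro10, LMM16]. The passage from $B$ to $B'$ is a large-scale relative of the "fat faces" of [KKL16, EK24].

## 2 Spectral Gap

Let $K$ be the stabilizer of $o$, a compact group with Haar probability measure $dk$. The visual boundary $\Delta$ of $X$ is a spherical building of dimension $d-1$, with a finite Weyl group $W$. Chambers of $\Delta$ are taken to be closed, and $K$ permutes them transitively. We fix a chamber $c_0$. The geodesic rays from $o$ to points of $c_0$ lie in a flat of dimension $d$.

Let $\rho(x,\xi,t)$ be the point at distance $t$ from $x$ on the ray toward $\xi\in\Delta$. This is a continuous function of $(x,\xi,t)$. Since $X$ is CAT(0),
$$\operatorname{dist}\big(\rho(x,\xi,t),\rho(y,\xi,t)\big)\le\operatorname{dist}(x,y).\tag{1}$$

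Let $\Gamma\le G$ be discrete. We write $L^2_0$ for the space of functions in $L^2(\Gamma\backslash G)$ with integral zero if $|X|<\infty$, and for all of $L^2(\Gamma\backslash G)$ otherwise. For $a\in G$, put
$$A_au(g):=\int_Ku(gka)\,dk .$$
We say that $\Gamma$ has a *spectral gap*, with constants $\lambda,\kappa>0$, if
$$\|A_au\|_2\le\lambda e^{-\kappa\operatorname{dist}(o,ao)}\|u\|_2$$
for all $a\in G$ and all right $K$-invariant $u\in L^2_0$.

**Theorem 2.1** (Oh [Oh02, Theorem 1.1]). *Let $G$ be simple of higher rank. There are $\lambda,\kappa>0$ such that*
$$|\langle\pi(a)u,v\rangle|\le\lambda e^{-\kappa\operatorname{dist}(o,ao)}\|u\|\,\|v\|$$
*for all $a\in G$, every unitary representation $\pi$ without non-zero invariant vectors, and all $K$-fixed vectors $u,v$.*

Since $L^2_0$ has no non-zero invariant vectors, all discrete subgroups of such a group have a spectral gap with the same constants. If $G$ has several factors, then $A_a$ is the product of the commuting contractions given by the coordinates of $a$. Hence the condition can be checked one factor at a time.

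## 3 Small Sets

We write $B^r$ for the open $r$-neighborhood of $B\subseteq X$, and put
$$\Omega_r:=\{g:\operatorname{dist}(go,o)<r\},\qquad\Omega(x):=\{g:\operatorname{dist}(go,x)<1\}.$$
These are open, relatively compact subsets of $G$. Each $\Omega(x)$ contains a left translate of $\Omega_{1/2}$. Note that $|B|$ is the measure of the image of $\bigcup_{x\in B}\Omega(x)$ in $\Gamma\backslash G$. In particular, $|\cdot|$ is monotone and countably subadditive.

**Lemma 3.1.** *For each $r>0$ there is a number $\nu(r)$, independent of $\Gamma$, such that $|B^r|\le\nu(r)|B|$ for all $\Gamma$-invariant $B$.*

*Proof.* Cover the closed ball of radius $r+1$ about $o$ by open unit balls centered at $h_1o,\dots,h_{\nu(r)}o$. If $\operatorname{dist}(go,B^r)<1$, then $\operatorname{dist}(gh_jo,B)<1$ for some $j$. Right translation by $h_j$ preserves the measure on $\Gamma\backslash G$. ∎

**Lemma 3.2.** *Let $C\subseteq X$ be compact. There is a number $\ell$ such that, for every subgroup $H\le\Gamma$ and every $H$-invariant set $B$, at most $\ell|B|_H$ cosets $H\gamma\subseteq\Gamma$ satisfy $B\cap\gamma C\ne\emptyset$. In particular, a $\Gamma$-invariant set with $|B|<1/\ell$ misses $C$.*

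*Proof.* Choose a non-empty, relatively compact, open set $O\subseteq G$ whose $\Gamma$-translates are pairwise disjoint. Choose $r$ larger than the diameter of $Oo\cup C$. If $B$ meets $\gamma C$, then $\gamma Oo\subseteq B^r$. For distinct cosets $H\gamma$, the sets $\gamma O$ embed disjointly in $H\backslash G$. So the number of such cosets is at most $|B^r|_H/\mu(O)$, and Lemma 3.1 applies. ∎

We now define the set $B'$. It depends on two parameters, $R\geq1$ and $\eta>0$. Put $S:=\{\rho(o,\xi,R):\xi\in c_0\}$. For an arbitrary set $B\subseteq X$, let
$$\Phi_B(g):=\text{the Haar measure of }\{k\in K: gkS\cap B^2\neq\emptyset\},$$
$$B':=\{x\in X:\ \Phi_B(g)\ge\eta\ \text{ for all }g\in\Omega(x)\}.$$
The function $\Phi_B$ is lower semicontinuous. Every subgroup of $G$ that preserves $B$ also preserves $B'$.

**Proposition 3.3.** *Suppose $\Gamma$ has a spectral gap. For every $\eta>0$ there are $R\geq1$ and $\varepsilon>0$, depending only on $G$, $\eta$ and the gap constants, such that*
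$$|B'|\le\tfrac12|B|$$
*for every $\Gamma$-invariant $B$ with $|B|<\infty$ and $|B|\le\varepsilon|X|$.*

*Proof.* The set $S$ lies in a sphere of radius $R$ in a flat of dimension $d$. So it is covered by $J\le J_0R^{d-1}$ balls of radius $1/2$ centered in $S$, where $J_0$ depends only on $d$. Moving the centers into the orbit $Go$, we find $a_1,\dots,a_J\in G$ with $\operatorname{dist}(o,a_jo)\geq R-1$ such that the closed unit balls about the points $a_jo$ cover $S$.

Let $u$ be the indicator function of $\{\Gamma g:\operatorname{dist}(go,B)<3\}$. It is right $K$-invariant, and
$$\|u\|_2^2=\int u=|B^2|\le\nu(2)|B|.$$
If $gkS$ meets $B^2$, then $u(gka_j)=1$ for some $j$. Hence $\Phi_B\le\sum_jA_{a_j}u$.

Write $u=u_0+m$, where $u_0\in L^2_0$ and $m=|B^2|/|X|$ is a constant, equal to zero if $|X|=\infty$. Then $\|u_0\|_2\le\|u\|_2$ and
$$\Phi_B\le Jm+\sum_jA_{a_j}u_0 .$$
Suppose $Jm\le\eta/2$. By definition, $\Phi_B\geq\eta$ on $\bigcup_{x\in B'}\Omega(x)$. Therefore Chebyshev's inequality gives
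$$|B'|\le\frac4{\eta^2}\Big\|\sum_jA_{a_j}u_0\Big\|_2^2\le\frac4{\eta^2}J_0^2R^{2d-2}\lambda^2e^{-2\kappa(R-1)}\nu(2)\,|B| .$$
Choose $R$ so that the coefficient of $|B|$ is at most $1/2$. Then choose $\varepsilon$ with $J_0R^{d-1}\nu(2)\varepsilon\le\eta/2$, which ensures that $Jm\le\eta/2$. ∎

## 4 Connectivity of Subcomplexes at Infinity

For chambers $c,e$ of $\Delta$, let $[c,e]$ be the set of chambers on minimal galleries from $c$ to $e$. It is contained in every apartment containing $c$ and $e$, so it has at most $|W|$ elements. If $e'\in[c,e]$, then $[c,e']\subseteq[c,e]$.

The next lemma is the usual argument for the Solomon–Tits theorem; compare [AB08, Chapter 4].

**Lemma 4.1.** *Let $\mathcal D$ be a finite set of chambers and let $c\in\mathcal D$. Suppose $[c,e]\subseteq\mathcal D$ for all $e\in\mathcal D$. Then the union of the chambers in $\mathcal D$ is $(d-2)$-connected.*

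*Proof.* For $d=1$ we only claim that the union is non-empty, so let $d\geq2$. Add the chambers in order of non-decreasing gallery distance from $c$. Let $e\neq c$, and call a panel of $e$ *descending* if it is crossed by the last step of a minimal gallery from $c$ to $e$. There is at least one descending panel, and each lies in an earlier chamber.

Conversely, suppose a face $a$ of $e$ lies in an earlier chamber. The projection of $c$ to $a$ is the unique chamber containing $a$ that is nearest to $c$, so it is different from $e$. By the gate property, some minimal gallery from $c$ to $e$ passes through this projection and from there on consists of chambers containing $a$. Thus $a$ lies in a descending panel.

So $e$ is attached along a non-empty union of its panels. This either preserves the homotopy type or attaches a cell of dimension $d-1$. ∎

Put $N:=2d-1$. Let $\sigma$ be a cube of dimension at most $N$, and suppose each face $\tau\le\sigma$, including $\sigma$ itself, is labeled by a chamber $c_\tau$. By induction on dimension, define
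$$\mathcal D(\tau):=\{c_\tau\}\ \cup\bigcup_{\tau'<\tau}\ \bigcup_{e\in\mathcal D(\tau')}[c_\tau,e],$$
and let $\Delta(\tau)\subseteq\Delta$ be the union of the chambers in $\mathcal D(\tau)$. From Lemma 4.1 and an induction on dimension, we infer:

**Observation 4.2.** *The complex $\Delta(\tau)$ is $(d-2)$-connected and contains $\Delta(\tau')$ for all $\tau'\le\tau$. It has at most $n_0:=(3^N|W|)^N$ chambers. Moving all labels by $g\in G$ replaces $\Delta(\tau)$ by $g\Delta(\tau)$.* ∎

No general position of the labels is required here. We next choose them at random. All events below are Borel, since the Weyl distance is a Borel function and the sets $[c,e]$ are finite.

**Lemma 4.3.** *There is a constant $P$, depending only on $G$, with the following property. Let $g\in G$, and let $g_\tau$, for $\tau\le\sigma$, be independent random elements of $G$. Suppose each $g_\tau$ is uniformly distributed in an open subset of $g\Omega_3$ of measure at least $\mu(\Omega_{1/2})$. Put $c_\tau:=g_\tau c_0$. Then, for all $R$ and $B$,*
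$$\operatorname{Prob}\big[\rho(go,\xi,R)\in B^2\text{ for some }\xi\in\Delta(\sigma)\big]\le P\,\Phi_B(g).$$

*Proof.* Translating by $g^{-1}$, we may assume that $g=1$. The joint law of the $g_\tau$ is at most $(\mu(\Omega_3)/\mu(\Omega_{1/2}))^{3^N}$ times the law of independent uniform elements of $\Omega_3$. So it suffices to consider the latter law.

That law does not change if we multiply all $g_\tau$ on the left by one further independent, Haar distributed element $k\in K$. Doing so replaces $\Delta(\sigma)$ by $k\Delta(\sigma)$. Fix the $g_\tau$ and let $k$ vary. For each chamber $e$ of $\Delta(\sigma)$, the chamber $ke$ has the same law as $kc_0$, because $K$ is transitive on chambers. So $ke$ contains a point $\xi$ with $\rho(o,\xi,R)\in B^2$ with probability $\Phi_B(1)$. Now sum over the at most $n_0$ chambers $e$. ∎

## 5 Descending Directions

From now on, we fix
$$\eta:=\frac1{8\cdot9^NP}.$$
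This depends only on $G$. The radius $R$ is arbitrary in this section.

We shall use the Lovász Local Lemma [EL75]: if each of finitely many events has probability at most $p$, each is mutually independent of all but at most $m\geq1$ of the others, and $4pm\le1$, then with positive probability none of them occurs.

The following proposition treats two sets at once, as will be needed in Section 9.

**Proposition 5.1.** *Let $\Lambda\le G$ be discrete, and let $B,T\subseteq X$ be $\Lambda$-invariant. Suppose $\Lambda$ acts freely and cocompactly on a simplicial complex $Z$ of dimension at most $d-1$. Let $f\colon Z\to X$ be an equivariant map that misses $B'\cup T'$. Then there is a continuous equivariant map $\xi\colon Z\to\Delta$ with*
$$\rho(f(z),\xi(z),R)\notin B\cup T\qquad\text{for all }z\in Z.$$

*Proof.* We first pass to a complex whose local complexity depends only on $d$.

The quotient $\bar Z=\Lambda\backslash Z$ is a compact polyhedron of dimension at most $d-1$. Embed it piecewise linearly in $\mathbb R^N$, where it is a retract of a neighborhood. Take a fine cubical grid, and let $\bar Y$ be the union of the closed grid cubes that meet $\bar Z$. Using the retraction, we extend the covering $Z\to\bar Z$ to a $\Lambda$-covering $Y\to\bar Y$, and we extend $f$ to an equivariant map $f\colon Y\to X$ with the same image. If the grid is fine enough, then $f(\sigma)$ has diameter less than $1$ for every cube $\sigma$ of $Y$.

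Each cube has at most $3^N$ faces and is a face of at most $3^N$ cubes. Distinct faces of a cube of $Y$ lie in distinct $\Lambda$-orbits.

Choose points $x_\tau\in f(\tau)$ equivariantly. For one cube $\tau$ in each orbit, choose $g_\tau$ uniformly in $\Omega(x_\tau)$, independently for different orbits. Extend by $g_{\gamma\tau}:=\gamma g_\tau$. The labels $c_\tau:=g_\tau c_0$ define an equivariant family of complexes $\Delta(\sigma)$.

Let $\sigma$ be an orbit representative. Since $x_\sigma\notin B'$, there is $g\in\Omega(x_\sigma)$ with $\Phi_B(g)<\eta$. Every point of $f(\sigma)$ is at distance less than $2$ from $go$. Consequently, $\Omega(x_\tau)\subseteq g\Omega_3$ for every face $\tau\le\sigma$. By Lemma 4.3, the event that $\rho(go,\xi,R)\in B^2$ for some $\xi\in\Delta(\sigma)$ has probability at most $P\eta$. If this event does not occur, then by (1),
$$\rho(x,\xi,R)\notin B\qquad\text{for all }x\in f(\sigma)\text{ and }\xi\in\Delta(\sigma).$$

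The same argument applies to $T$, possibly with a different $g$. Let $\mathcal E_\sigma$ be the union of the two events. It has probability at most $2P\eta$, and it depends only on the variables attached to the faces of $\sigma$. So it is mutually independent of all but at most $9^N$ of the other events. By our choice of $\eta$, the Local Lemma provides labels for which no $\mathcal E_\sigma$ occurs. By equivariance, we then have
$$\rho(x,\xi,R)\notin B\cup T\qquad\text{for all cubes }\sigma,\text{ all }x\in f(\sigma),\text{ and all }\xi\in\Delta(\sigma).\tag{2}$$

Finally, triangulate $\bar Z$ so that its intersection with each cube is a subcomplex, and lift this triangulation to $Z$. For a simplex $s$ of $Z$, let $\sigma(s)$ be the smallest cube containing it. We construct $\xi$ equivariantly, by induction on skeleta, so that $\xi(s)\subseteq\Delta(\sigma(s))$. The boundary of $s$ is a sphere of dimension at most $d-2$, and it is already mapped into $\Delta(\sigma(s))$. By Observation 4.2, the map extends over $s$. The claim now follows from (2). ∎

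## 6 Connectivity of Complements of Small Sets

For $B\subseteq X$, put
$$B_0:=B,\qquad B_{j+1}:=(B_j)',\qquad B^*:=\bigcup_{j\geq0}(B_j)^{R+2}.$$

**Proposition 6.1.** *Let $\Lambda$, $B$, $T$ and $Z$ be as in Proposition 5.1. Suppose the equivariant map $f\colon Z\to X$ misses $B_j\cup T_j$ for some $j$. Then $f$ is equivariantly homotopic to a map that misses $B\cup T$, by a homotopy that is stationary outside $f^{-1}(B^*\cup T^*)$.*

*Proof.* We use induction on $j$, the case $j=0$ being trivial. Put $F:=B_{j-1}\cup T_{j-1}$, and let $\xi$ be given by Proposition 5.1 for these two sets. Choose a continuous $\Lambda$-invariant function $\theta\colon X\to[0,1]$ that equals $1$ on $F^{R+1}$ and vanishes outside $F^{R+2}$. Define
$$f_t(z):=\rho\big(f(z),\,\xi(z),\,t\,\theta(f(z))R\big),\qquad0\le t\le1.$$

If $f(z)\in F^{R+1}$, then $f_1(z)=\rho(f(z),\xi(z),R)$, which is not in $F$. Otherwise $f(z)$ is at distance at least $R+1$ from $F$ and moves by at most $R$, so again $f_1(z)\notin F$. Only points of $f^{-1}(F^{R+2})$ are moved, and $F^{R+2}\subseteq B^*\cup T^*$. Now apply the induction hypothesis to $f_1$. ∎

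*Proof of Theorem 1.2.* Let $R$ and $\varepsilon$ be given by Proposition 3.3 for our fixed $\eta$. By induction, $|B_j|\le2^{-j}|B|$. Hence Lemma 3.1 gives
$$|B^*|\le2\nu(R+2)\,|B|.\tag{3}$$
The image of $f$ lies in $\Gamma C$ for some compact set $C$. By Lemma 3.2, it misses $B_j$ for large $j$. Apply Proposition 6.1 with $\Lambda=\Gamma$ and $T=\emptyset$. ∎

## 7 Finiteness Properties of Lattices

Let $\Gamma$ be a lattice with a spectral gap, and let $X_r$ be the closed $r$-neighborhood of $\Gamma o$. Since the covolume is finite, $|X\setminus X_r|\to0$ as $r\to\infty$. From (3) and Lemma 3.2, we infer:

**Observation 7.1.** *Let $C\subseteq X$ be compact. For all large $r$, the set $T=X\setminus X_r$ satisfies $|T|\le\varepsilon|X|$, and $T^*$ misses $\Gamma C$.* ∎

*Proof of Theorem 1.3.* Given $r$, use Observation 7.1 to find $r'\geq r$ such that $T=X\setminus X_{r'}$ satisfies $|T|\le\varepsilon|X|$ and $T^*\cap X_r=\emptyset$.

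Let $Z_0$ be a finite complex of dimension at most $d-1$. A map $Z_0\to X$ extends to an equivariant map $\Gamma\times Z_0\to X$. By Theorem 1.2, it can be deformed into $X_{r'}$ without moving any point that already maps to $X_r$.

Since $X$ is contractible, every sphere and every cycle of dimension at most $d-2$ in $X_r$ has a filling in $X$. By the previous paragraph, it has a filling in $X_{r'}$.

The filtration $(X_r)$ is cofinal with a filtration by cocompact invariant subcomplexes, and cell stabilizers are finite. Brown's criteria [Bro87, Theorems 2.2 and 3.2] show that $\Gamma$ is of type $FP_{d-1}$, and that it is finitely presented if $d\geq3$. So $\Gamma$ is of type $F_{d-1}$.

By [Gan12], a non-uniform lattice on a locally finite contractible complex of dimension $d$ is not of type $FP_d$. This gives the second assertion. ∎

## 8 Cocycles of Small Support

We regard cochains with local coefficients on a quotient as equivariant cochains with values in a module.

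**Lemma 8.1.** *Let a group $H$ act freely on a simplicial complex $E$, and let $\alpha$ be an equivariant $i$-cocycle. Let $U$ be the union of the open stars of the simplices in the support of $\alpha$, and let $Y\subseteq E^{(i)}$ be an invariant subcomplex. Suppose the inclusion $E^{(i)}\to E$ is equivariantly homotopic to a map that misses $U$, and that $Y$ stays outside $U$ throughout the homotopy. Then $\alpha=\delta\beta$ for an equivariant cochain $\beta$ that vanishes on $Y$.*

*Proof.* The cocycle $\alpha$ vanishes on the subcomplex $E\setminus U$. The inclusion $(E^{(i)},Y)\to(E,E\setminus U)$ is homotopic, as a map of pairs, to a map into $E\setminus U$. So it induces the zero map in relative equivariant cohomology. The complexes $E^{(i)}$ and $E$ have the same cochains in degrees up to $i$, and the claim follows. ∎

Now fix a $D$-bounded triangulation of $X$. For a $\Gamma$-invariant set $B$, let $n(B)$ be the number of orbits of closed simplices that meet $B$.

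**Lemma 8.2.** *There is $L_0$, depending only on $G$ and $D$, such that $L_0^{-1}|B|\le n(B)\le L_0|B|$.*

*Proof.* For a simplex $s$, the set $\{g:\operatorname{dist}(go,s)<1\}$ has measure between $\mu(\Omega_{1/2})$ and $\mu(\Omega_{D+2})$. Hence $|B|\le n(B)\,\mu(\Omega_{D+2})$.

For the other inequality, sum these measures over orbit representatives of the simplices that meet $B$. Since $\Gamma$ acts freely on simplices, unfolding gives
$$n(B)\,\mu(\Omega_{1/2})\le\int_{\Gamma\backslash G}\#\{s: s\cap B\ne\emptyset,\ \operatorname{dist}(go,s)<1\}\,d\mu(g)\le D\,|B^{D+1}|.$$
Now use Lemma 3.1. ∎

*Proof of Theorem 1.4.* Let $B$ be the union of the open stars of the simplices in the support of $\alpha$. Each simplex meets boundedly many others, so $n(B)$ is at most a constant times $\|\alpha\|$. Also $n(X)=\#M$. By Lemma 8.2, Theorem 1.2 applies to $B$ once $\|\alpha\|/\#M$ is small enough, and $n(B^*)\le L\|\alpha\|$ for a suitable constant $L$.

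Let $Z$ be the union of the closed simplices of $X^{(i)}$ that meet $B^*$, and let $Y$ be the union of those that do not. The group $\Gamma$ acts freely and cocompactly on $Z$. Theorem 1.2 pushes $Z$ off $B$ without moving $Z\cap Y$. Extend this homotopy by the constant homotopy on $Y$.

By Lemma 8.1, $\alpha=\delta\beta$ with $\beta$ vanishing on $Y$. Therefore $\|\beta\|\le n(B^*)\le L\|\alpha\|$. ∎

*Proof of Corollary 1.5.* By Theorem 2.1, the gap constants depend only on $G$.

(1) Let $i<d$. By Theorem 1.4, an $i$-cocycle that is not a coboundary has more than $\varepsilon\,\#M$ cells in its support. Moreover, every $i$-coboundary $\alpha$ has a primitive $\beta$ with
$$\|\beta\|\le\max(L,\varepsilon^{-1})\,\|\alpha\|.$$
Indeed, for small $\alpha$ this is Theorem 1.4, and otherwise $\|\beta\|\le\#M\le\varepsilon^{-1}\|\alpha\|$. These two properties constitute cosystolic expansion of the $(d-1)$-skeleton.

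Gromov's overlap theorem, in the form proved in [DKW18], says that these two properties with $\mathbb F_2$-coefficients imply the stated overlap property, provided each cell meets only a sufficiently small proportion of the cells. This proviso holds when $\#M$ is large. For bounded $\#M$ the overlap property is trivial.

(2) Lift a smooth triangulation of $M$ to $M'$, and consider the dual cell decomposition. The Federer–Fleming deformation theorem (see [ECH+92, §10.3]) replaces $z$ by a cellular cycle $z'$, homologous to $z$ through a chain $w$. Both the number of cells of $z'$ and the volume of $w$ are at most a constant times $\operatorname{vol}z$, and the constant depends only on $M$. A cellular cycle modulo $2$ of codimension $i$ is an $i$-cocycle of the triangulation. Apply Theorem 1.4 to it.

(3) If $\#M=\infty$, then Theorem 1.4 applies to every finitely supported cocycle. So $H^i_c(M;A)=0$ for $i<d$. If $X$ is a symmetric space, then $M$ is an oriented aspherical manifold. Poincaré duality gives $H_{\dim X-i}(\Gamma;A)=0$ for all $i<d$ and all $\Gamma$-modules $A$. ∎

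## 9 Actions on Complexes of Small Dimension

Let $G$ and $\Gamma$ be as in Theorem 1.6. It suffices to prove that theorem for a subgroup of finite index. We may therefore assume that $\Gamma$ is torsion-free.

Indeed, in characteristic zero this follows from Selberg's lemma. In the cocompact case it follows because $\Gamma$ is residually finite and has finitely many conjugacy classes of finite subgroups.

Then $\Gamma$ has a finite classifying space. This is clear if $\Gamma$ is cocompact. Otherwise $k$ is archimedean, $\Gamma$ is arithmetic by Margulis' theorem, and [BoSe73] applies.

**Proposition 9.1.** *Let $H\le\Gamma$ have infinite index, and let $A$ be an $H$-module. Then*
$$H^i(\Gamma;\operatorname{Ind}_H^\Gamma A)=0\qquad\text{for all }i<d.$$

*Proof.* Let $E$ be the universal cover of a finite simplicial classifying space for $\Gamma$. The cohomology in question is computed by the $H$-equivariant $A$-valued cochains on $E$ that are supported on finitely many $H$-orbits. Let $\alpha$ be such a cocycle of degree $i$, and let $U$ be the union of the open stars of the simplices in its support. We call an $H$-invariant set *bounded* if it is relatively compact modulo $H$. Thus $U$ is bounded.

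Choose $\Gamma$-equivariant maps $u\colon E\to X$ and $w\colon X\to E$, and a $\Gamma$-equivariant homotopy from the identity of $E$ to $wu$. By Theorem 2.1, the groups $\Gamma$ and $H$ have the same gap constants. So we can use the same radius $R$ for both.

By Observation 7.1, there is $r$ such that $T:=X\setminus X_r$ has $T^*\cap u(E)=\emptyset$. Put
$$B:=X_r\cap w^{-1}(U).$$
The restriction of $w$ to $X_r$ is proper, since $\Gamma$ acts properly and cocompactly on both $X_r$ and $E$. So $B$ is bounded, and $|B|_H<\infty$.

Since $H$ has infinite covolume, Proposition 3.3 applies to $B$ and $H$. It gives $|B_j|_H\to0$ and $|B^*|_H<\infty$. By Lemma 3.2, the map $u$ misses $B_j$ for large $j$, and $u^{-1}(B^*)$ is bounded.

Apply Proposition 6.1 with $\Lambda=H$ to the union of the closed simplices of $E^{(i)}$ that meet $u^{-1}(B^*)$. Keep the rest of $E^{(i)}$ fixed. We obtain an $H$-equivariant homotopy from $u|_{E^{(i)}}$ to a map $u_1$ that misses $B\cup T$. This homotopy is stationary outside a bounded set. The image of $u_1$ lies in $X_r\setminus B$, so $wu_1$ misses $U$.

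Now deform the inclusion $E^{(i)}\to E$ first to $wu$ and then to $wu_1$. The first homotopy is proper, being $\Gamma$-equivariant on a cocompact complex. The second is stationary outside a bounded set. Hence the points whose tracks meet $U$ form a bounded set. By Lemma 8.1, $\alpha=\delta\beta$ for a cochain $\beta$ supported on finitely many $H$-orbits. ∎

*Proof of Theorem 1.6.* Suppose $\Gamma$ acts on an acyclic complex of dimension $m<d$, and that every cell stabilizer has infinite index. Each cellular chain group $C_j$ is a direct sum of modules induced from cell stabilizers. The cohomology of $\Gamma$ commutes with direct sums, because $\Gamma$ has a finite classifying space. So Proposition 9.1 gives
$$H^j(\Gamma;C_j)=0\qquad\text{for }0\le j\le m.$$

Let $Z_j\subseteq C_j$ be the module of reduced cycles, and put $Z_{-1}:=\mathbb Z$. Acyclicity gives exact sequences $0\to Z_j\to C_j\to Z_{j-1}\to0$, with $Z_m=0$. The connecting homomorphisms therefore form a chain of injections
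$$\mathbb Z=H^0(\Gamma;Z_{-1})\hookrightarrow H^1(\Gamma;Z_0)\hookrightarrow\cdots\hookrightarrow H^{m+1}(\Gamma;Z_m)=0,$$
which is absurd. So some cell has a finite orbit.

For an isometric action on a complete CAT(0) complex, this yields a bounded orbit, and the circumcenter of that orbit is a fixed point. ∎
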